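\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbf{C}}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\PP{\mathbf{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cU{\mathcal{U}}
\newcommand\fa{\mathfrak{a}}
\newcommand\wdg{{\textstyle\bigwedge}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Chevalley--Warning for abelian varieties]{A Chevalley--Warning theorem for abelian varieties, and the size of universal group laws}
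\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a general principally polarized abelian variety of dimension $g$ over a finite field of large characteristic, effective divisors of classes $n_1\Theta,\dots,n_r\Theta$ have a common rational point whenever $n_1+\dots+n_r\leq g/40$. This is optimal up to the constant. It follows that the least level of a theta embedding with a universal biquadratic group law grows linearly with $g$. In particular, the universal group laws of Edwards curves and of their genus~2 analogs have no counterpart on a general abelian variety of large dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{section1}

In~\cite{BL}, which builds on~\cite{Ed}, Bernstein and Lange show that a single formula adds every pair of rational points of an Edwards curve, provided that one parameter is a nonsquare. Such a formula is called a universal group law, or a $K$-complete addition law. Arene, Kohel and Ritzenthaler~\cite{AKR} construct one for every genus~$2$ Jacobian over $\F_q$, $q\geq 7$, in its classical embedding in $\PP^{15}$, and for every abelian variety over a finite field in a suitable larger embedding. Flynn and Khuri-Makdisi~\cite{FKM} obtain one for a family of genus~$2$ Jacobians in a much smaller model, inside $\PP^3\times\PP^3$.

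Each of these constructions rests on a divisor without rational points. Say that a divisor or line bundle on a principally polarized abelian variety $(A,\Theta)$ has \emph{level} $n$ if it is numerically equivalent to $n\Theta$. The divisors behind~\cite{BL} and~\cite{FKM} have level~$2$, and the one for $\PP^{15}$ has level~$4$. This raises the question of whether level~$2$, or any fixed level, suffices in all dimensions.

In this article we show that no fixed level suffices, and we find the true order of growth. The obstruction is an analog of the Chevalley--Warning theorem. Let $\cA_g$ be the coarse moduli scheme over $\Z$ of principally polarized abelian varieties of dimension $g$. We prove that \emph{there is a nonempty open subscheme $\cU_g\subset\cA_g$ such that, on any member of $\cU_g$ over a finite field, effective divisors whose levels add up to at most $g/40$ have a common rational point}. For $q$ a power of a large prime, $\cU_g$ contains all but a proportion $O_g(1/q)$ of $\cA_g(\F_q)$. On the other hand there is always a divisor of level $6g$ without rational points. So, for members of $\cU_g$, the least level of an embedding with a universal biquadratic group law lies between $g/40$ and $6g$. We know of no earlier lower bound for this level. The lower bound $g+1$ of~\cite{AKR} concerns a different quantity, the number of laws needed to cover all geometric points.

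In Section~\ref{section2}, we establish the geometric input, Theorem~\ref{thmDegree}: subvarieties of small codimension in the generic abelian variety have degree divisible by $g!$. The use of Mumford degenerations with many parameters to constrain cycle classes is due to Engel, de Gaay Fortman and Schreieder~\cite{EGFS}. By that method, Engel and Schreieder~\cite{ES} show that if $k<g$ and $m\Theta^k/k!$ is algebraic on a very general $A$, then every prime up to $(k+1)/2$ divides $m$. Their bound is exponential in $k$, whereas we need a factorial one, so we give a separate argument with tropical cycles. In Section~\ref{section3}, we prove the main result, Theorem~\ref{thmCW}. As in Koll\'ar's proof~\cite{Ko} of Ax's conjecture in characteristic zero, we use the singularities of a pair to find a geometrically irreducible subvariety. His Fano hypothesis is not available, and Theorem~\ref{thmDegree} takes its place. In Section~\ref{section4}, we deduce the results on group laws, Theorem~\ref{thmLaws} and Corollary~\ref{corLaws}.

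\section{Degrees of subvarieties of the generic abelian variety}
\label{section2}

Call $(A,\Theta)$ \emph{generic} if its moduli point is the generic point of $\cA_g$; its ground field then has characteristic zero. Write $\deg Z=\Theta^{\dim Z}\cdot Z$. The aim of this section is Theorem~\ref{thmDegree}. Nothing else from it is needed afterwards, so the reader may take that theorem on trust and go to Section~\ref{section3}.

The plan is as follows. We define a chain complex $\cQ$ from flags of sublattices of $\Z^g$, and show that certain standard cycles are divisible by $k!$ in its homology. We then degenerate $A$, with one parameter for each sublattice. The tropicalizations of a subvariety of codimension $k$ assemble into a cocycle on $\cQ$, whose values on the standard cycles compute the degree.

\subsection*{Posets of summands}
A lattice is a free abelian group of finite rank. Let $U$ be a summand of a lattice $E$, with $E/U$ of rank $g$. Let $\cP(E,U)$ be the poset of sublattices $W$, including $0$, such that $W\cap U=0$ and $W+U$ is a summand of $E$. It is closed under intersections.

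\begin{lemma}
\label{lemConnected}
Let $\cK$ be the simplicial complex of finite subsets of $E$ that lie in a coset of some $W\in\cP(E,U)$. Then $\cK$ is $(g-3)$-connected.
\end{lemma}
\begin{proof}
Put $\hat E=E\oplus\Z e$. For a simplex $\sigma$, let $W_\sigma$ be the least member of $\cP(E,U)$ containing the differences of its vertices. Its rank is at most $\dim\sigma$. Put $M_\sigma=U\oplus W_\sigma\oplus\Z(x+e)$, for any $x\in\sigma$, and put $M_\emptyset=U$. Let $O_\sigma$ be the poset of nonempty sequences $(x_i)$ in $E$ for which the $x_i+e$ form a basis of a summand of $\hat E/M_\sigma$. By van der Kallen's theorem \cite[Theorem~2.6]{vdK} for the ring $\Z$, this poset is $(\operatorname{rank}E-\operatorname{rank}M_\sigma-3)$-connected. Hence it is $(g-4-\dim\sigma)$-connected, where $\dim\emptyset=-1$. Also $O_{\sigma'}\subset O_\sigma$ when $\sigma\subset\sigma'$. Forgetting the order gives a map $|O_\emptyset|\to|\cK|$, which takes $|O_\sigma|$ into the closed star of $\sigma$.

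A $j$-simplex of the barycentric subdivision of the $(g-3)$-skeleton of $\cK$ is a chain $\sigma_0\subset\dots\subset\sigma_j$, and $O_{\sigma_0}$ is $(j-1)$-connected. So, by induction on $j$, we can map this skeleton to $|O_\emptyset|$, sending each such simplex into $|O_{\sigma_0}|$. This map is null-homotopic, since $O_\emptyset$ is $(g-3)$-connected. Its composite with $|O_\emptyset|\to|\cK|$ is homotopic to the inclusion, since both maps send each such simplex into the closed star of $\sigma_0$, which is contractible.
\end{proof}

For a functor $G$ from lattices to abelian groups, let $C(E,U;G)$ be the complex with $G(E)$ in degree $0$ and
\[
\bigoplus_{W_0\subsetneq\dots\subsetneq W_j\ \text{in}\ \cP(E,U)}G(W_0)
\]
in degree $j+1$, with the usual simplicial differential. Complexes of this kind go back to Lusztig~\cite{Lu}. The complex is exact as a functor of $G$, and we write $H_i(G)$ for its homology. Recall that $G$ has degree at most $k$ if its $(k+1)$st cross effect vanishes, and that this property passes to subquotients.

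\begin{proposition}
\label{propVanishing}
If $G$ has degree at most $k$ and $i+k\leq g-2$, then $H_i(G)=0$.
\end{proposition}
\begin{proof}
We use induction on $i$, and for fixed $i$ on $k$, treating all pairs $(E,U)$ at once. For $k=0$ the functor is constant, and the poset has a least element.

Let $k\geq1$. The $k$th cross effect of $G$ is multiadditive, so its diagonal has the form $W\mapsto W^{\otimes k}\otimes M$. The natural map from this functor to $G$ is surjective on $k$th cross effects. So its cokernel has degree at most $k-1$, while its kernel has degree at most $k$. By induction and the long exact sequences, we may assume that $G(W)=W\otimes G'(W)$, with $G'$ of degree at most $k-1$.

Let $B^+(W)$ be the part of the bar complex in positive degrees. It has $\Z[W^a]$ in degree $a\geq1$, and homology $\wdg^jW$ in degree $j\geq1$. Let $\mathbf H_*$ be the total homology of $C(E,U;B^+\otimes G')$. There is a spectral sequence
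\[
E^2_{p,j}=H_p(\wdg^j\otimes G')\Longrightarrow\mathbf H_{p+j},\qquad j\geq1.
\]
No differential enters $E_{i,1}$. Those leaving it land in $E_{i-r,r}$ with $r\geq2$, which vanishes by induction. It is therefore enough to show that $\mathbf H_{i+1}=0$.

The part of bar degree $a$ is a direct sum of complexes $C_x$, indexed by $x\in E^a$. Call $x$ good if its entries lie in a member of $\cP(E,U)$. There is then a least such member $W_x$, of rank at most $a$. Writing $E=W_x\oplus E'$ with $U\subset E'$, we have $C_x=C(E',U;G'(W_x\oplus-))$. By induction this has no homology in degree $i+1-a$. So the subcomplex formed by the good $x$ has no homology in degree $i+1$.

If $x$ is not good, $C_x$ is $G'(E)$ in degree $0$. So the quotient by that subcomplex is $R\otimes G'(E)$, where $R$ is the bar complex of $E$ modulo the good tuples. Now $R$ is the complex of $E$-coinvariants of the ordered chains of the full simplex on $E$, relative to $\cK$. These relative chains form a complex of free $\Z[E]$-modules, acyclic in degrees at most $g-2$ by Lemma~\ref{lemConnected}. Hence $R\otimes G'(E)$ is acyclic in those degrees, which include $i+1$.
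\end{proof}

\subsection*{A complex of flags}
From now on fix $k\geq1$ and $g\geq2k+3$, and put $d=g-k$. Let $\Lambda=\Z^g$, with basis $e_1,\dots,e_g$, and let $V$ be the dual lattice. For a summand $W\subset V$, put $W^*=\Hom(W,\Z)$ and $T_W=\Hom(W,\R/\Z)$. Write $T=T_V=\Lambda_\R/\Lambda$. The bar complex $B(W^*)$ maps naturally to the singular chains of $T_W$, by means of affine simplices, and it computes the homology of $T_W$. Let $\cQ$ be the total complex of
\[
\cQ_{j,a}=\bigoplus_{W_0\subsetneq\dots\subsetneq W_j}B_a(W_j^*)\otimes\wdg^kW_0,
\]
where the sum is over flags of summands of $V$. Omitting $W_0$ uses the inclusion $\wdg^kW_0\to\wdg^kW_1$, and omitting $W_j$ uses the restriction $W_j^*\to W_{j-1}^*$. The flag consisting of $V$ alone gives a map
\begin{equation}
\label{eqStandard}
\wdg^k\Lambda\otimes\wdg^kV=H_k(T)\otimes\wdg^kV\longrightarrow H_k(\cQ).
\end{equation}

\begin{corollary}
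\label{corFactorial}
We have $H_k(\cQ)\cong\Z$, and \eqref{eqStandard} is $k!$ times the natural pairing.
\end{corollary}
\begin{proof}
Let $U_\bullet$ be the simplicial abelian group given by the bar construction on $\Z$, so that $U_a=\Z^a$ and $B_a(W^*)=\Z[\Hom(W,U_a)]$. Taking graphs identifies a flag in $V$, together with a map $W_j\to U_a$, with a flag in $\cP(V\oplus U_a,U_a)$. So $\cQ$ maps to the complex $\wdg^k(V\oplus U_\bullet)$. By Proposition~\ref{propVanishing}, the cone is acyclic in degrees at most $k+1$, and we get an isomorphism on $H_k$.

The target is $\bigoplus_b\wdg^{k-b}V\otimes\wdg^bU_\bullet$, and the normalized complex of $\wdg^bU_\bullet$ is $\Z$ in degree $b$. Thus $H_k(\cQ)=\wdg^kU_k=\Z$. Under this identification $[\lambda_1|\cdots|\lambda_k]\otimes\eta$ is sent to $\langle\lambda_1\wedge\dots\wedge\lambda_k,\eta\rangle$. The class $\lambda_1\wedge\dots\wedge\lambda_k\in H_k(T)$ is represented by the alternating sum of the $k!$ permutations of this symbol.
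\end{proof}

For a subset $J\subset\{1,\dots,g\}$ of size $k$, write $e_J\in\wdg^k\Lambda$ and $e_J^*\in\wdg^kV$ for the dual basis vectors. By the corollary, there is a cycle $\gamma$ such that
\begin{equation}
\label{eqGamma}
e_J\otimes e_J^*\ \text{ is homologous to }\ k!\,\gamma\quad\text{for all }J.
\end{equation}
Fix a finite set $P$ of nonzero summands of $V$, containing $V$, such that \eqref{eqGamma} already holds in the subcomplex $\cQ_P$ given by the flags in $P$. Put $n=|P|$.

\subsection*{The degenerating family}
For $W\in P$, choose a basis of $W$, and let $Q_W=\sum s\otimes s$, summed over that basis. This is a positive semidefinite bilinear form on $\Lambda$, with kernel $W^\perp$. We write $Q(u)$ for $Q(u,u)$. Let $\C\{t\}$ be the ring of convergent power series in variables $(t_W)_{W\in P}$, and let $F$ be its field of fractions. Put $\omega(\lambda,\mu)=\prod_Wt_W^{Q_W(\lambda,\mu)}$. Mumford's construction~\cite{Mu} gives a principally polarized abelian variety $A$ with periods $\omega$, whose theta functions of even level $\ell$ are
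\[
\theta_a(z)=\sum_{\lambda\in\Lambda}\omega(a,\lambda)\,\omega(\lambda,\lambda)^{\ell/2}z^{a+\ell\lambda},\qquad a\in\Lambda.
\]
The coefficients in the multiplication formulas for these series converge, so $A$ and the $\theta_a$ are defined over $F$. Fix a finite extension $K$ of $F$, and a geometrically irreducible subvariety $Z\subset A_K$ of dimension $d$. We shall show that $g!$ divides $\deg Z$. Put $N=g!/d!$.

\subsection*{A polyhedron of valuations}
Normalizing a small polydisc $D$ in $K$ and resolving singularities gives a proper, surjective, generically finite map $\pi:S\to D$, with $S$ a complex manifold. We arrange that the preimage of $\{\prod t_W=0\}$ is a simple normal crossing divisor $\bigcup E_i$. After further blowing up and shrinking, each nonempty intersection $E_I$ meets $\pi^{-1}(0)$, and is connected if it lies in $\pi^{-1}(0)$.

Let $\Gamma$ be the set of real vectors $\alpha=(\alpha_i)\geq0$ whose support $I$ has $E_I\neq\emptyset$. Define the proper map
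\[
\beta:\Gamma\to\R_{\geq0}^P,\qquad\beta_W(\alpha)=\sum_i\alpha_i\ord_{E_i}t_W,
\]
and let $\Gamma^\circ=\beta^{-1}(\R_{>0}^P)$. For $\alpha\in\Gamma^\circ$ we have $E_I\subset\pi^{-1}(0)$. We identify $\alpha$ with the monomial valuation $v$ of $K$ that has weights $\alpha_i$ along $E_I$. Then $\beta_W(v)=v(t_W)$. For $c\in K^*$, the function $v\mapsto v(c)$ is continuous and piecewise linear, with finitely many pieces. Let $\Delta$ be the simplex with vertex set $P$, let $\Delta^\circ$ be its interior, and put $\Sigma=\beta^{-1}(\Delta^\circ)$.

The degree of $K/F$ may be divisible by any prime, and the next lemma shows that this does no harm. Its proof is suggested by Bhatt's theorem~\cite{Bh} that constant sheaves on absolute integral closures are perverse.

\begin{lemma}
\label{lemInjective}
The map $\beta^*:H_c^{n-1}(\Delta^\circ,\Z/N)\to H_c^{n-1}(\Sigma,\Z/N)$ is injective.
\end{lemma}
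\begin{proof}
Let $D^\circ=\{\prod t_W\neq0\}$ and $S^\circ=\pi^{-1}(D^\circ)$. We first show that $\pi^*$ is injective on $H^n_c(D^\circ,\Z/N)$. Let $j:D'\to D^\circ$ be the complement of a hypersurface such that $\pi$ is a covering over $D'$, and let $i$ be the inclusion of that hypersurface. Let $L$ be the local system $\pi_*\Z/N$ on $D'$. The map $\Z/N\to Rj_*L$ factors through $R\pi_*\Z/N$. Its cone $\mathcal F$ is a local system on $D'$, and $i^!\mathcal F=i^!(\Z/N)[1]$. Hence $\mathcal F[n]$ lies in ${}^pD^{\geq0}$. Since $D^\circ$ is Stein, Artin vanishing \cite[Theorem~10.3.8]{KS} gives $H_c^{n-1}(D^\circ,\mathcal F)=0$, and injectivity follows.

Next choose smooth metrics on the bundles $\OO(E_i)$, with canonical sections $\sigma_i$, and shrink $D$ slightly. For large $R$, the map
\[
\operatorname{Log}=\bigl(\max(0,-\log\|\sigma_i\|-R)\bigr)_i
\]
takes $S^\circ$ to $\Gamma$, and is proper over $\Gamma^\circ$ (compare~\cite{BJ}). Moreover $\beta\circ\operatorname{Log}$ differs from $(-\log|t_W|)_W$ by a bounded amount. Take a generator of $H_c^n(\R^P_{>0},\Z/N)$ supported at a point far from the boundary. By a linear homotopy, its pullbacks to $H^n_c(S^\circ,\Z/N)$ under these two maps agree. The second pullback is $\pi^*$ of a generator of $H_c^n(D^\circ,\Z/N)$. So $\beta^*$ is injective on $H_c^n(\R^P_{>0},\Z/N)$. Finally, $\Gamma^\circ=\Sigma\times\R_{>0}$.
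\end{proof}

\subsection*{The tropical cycles}
For $v\in\Sigma$, the form $Q_v=\sum v(t_W)Q_W$ is positive definite, and we also view it as an isomorphism $\Lambda_\R\to V_\R$. Over the completion $K_v$, the Berkovich space $A^{\rm an}$ is the quotient of the torus with character group $\Lambda$ by the periods. For a point $z$ of this torus, put $x=\log|z|\in V_\R$ and $y=Q_v^{-1}x$. This gives a map $y:A^{\rm an}\to T$. We use the following standard facts, for which see \cite{Gu1,Gu2,CLD}.

(a) The preimage of $Z^{\rm an}$ maps under $x$ onto a periodic, locally finite polyhedral complex of pure dimension $d$, with rational slopes. Its $d$-cells $C$ carry integer multiplicities $m_C$ that satisfy the balancing condition. Let $\xi_C\in\wdg^dV$ be a primitive multivector tangent to $C$, and use it to orient $C$. Transporting the cells to $T$ by $Q_v^{-1}$, we obtain a $d$-cycle
\[
z_v=\sum_Cm_C[C]\otimes\xi_C
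\]
on $T$, with coefficients in $\wdg^dV$.

(b) The multiplicities are local degrees. Let $\Omega\subset\Lambda_\R$ be an open set that injects into $T$. Suppose that $h_1,\dots,h_d\in K(Z)^*$ satisfy $\log|h_j|=Q_v(u_j,y)$ above $\Omega$, with $u_j\in\Lambda$. Let $\mu_C$ be Lebesgue measure on $C$, normalized by $\xi_C$. For continuous $\phi$ with compact support in $\Omega$, we have
\begin{equation}
\label{eqMultiplicity}
\sum_Cm_C\langle u_1\wedge\dots\wedge u_d,\xi_C\rangle^2\int_C\phi\,d\mu_C
=\int_{\R^d}\sum_{w\mid(v,r)}n_w\,\phi(y(w))\,dr.
\end{equation}
Here $(v,r)$ is the Gauss valuation on $K(h_1,\dots,h_d)$ with $\log|h_j|=r_j$, and $w$ runs through its extensions to $K(Z)$, with local degrees $n_w$. If the $h_j$ are algebraically dependent, the right hand side is read as zero.

(c) The canonical metric on $\Theta$ is smooth, with curvature $\sum d'y_i\wedge d''x_i$, and the $d$th power of the curvature has integral $\deg Z$ over $Z^{\rm an}$. Equivalently, the class $[z_v]\in H_d(T)\otimes\wdg^dV=\wdg^d\Lambda\otimes\wdg^dV$ satisfies
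\begin{equation}
\label{eqTrace}
\operatorname{trace}[z_v]=\deg Z/d!.
\end{equation}

\begin{lemma}
\label{lemFamily}
\begin{enumerate}
\item There is a finite list of pairs $(u,c)\in\Lambda\times K^*$ with the following property. For $v\in\Sigma$, each point $y$ in a fixed neighbourhood of $[0,1]^g$ that lies over the support of $z_v$ satisfies $k$ of the equations
\begin{equation}
\label{eqWalls}
Q_v(u,y)=v(c),
\end{equation}
with linearly independent vectors $u$.
\item The cycle $z_v$, viewed as a current, depends continuously on $v\in\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\nu_a=-\log|\theta_a(z)|+Q_v(a)/2\ell+\ell Q_v(y)/2$, which depends only on $a$ modulo $\ell$. Completing the square gives
\begin{equation}
\label{eqTheta}
\nu_a\geq\tfrac{\ell}{2}\min_{\lambda\in\Lambda}Q_v(a/\ell+\lambda-y),
\end{equation}
with equality if the minimum is attained only once. Suppose that $|s(a/\ell-y)|<1/2$ for all the vectors $s$ in our chosen bases. Then, for every $v$, the minimum is attained only at $\lambda=0$, and $|\theta_a(z)|=|z^a|$.

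Let $\Omega_a$ be the set of $y$ satisfying these inequalities for $a$ and for each $a+e_i$. For large $\ell$, finitely many $\Omega_a$ cover $[0,1]^g$. Above $\Omega_a$, the functions $f_i=\theta_{a+e_i}/\theta_a$ are units with $\log|f_i|=Q_v(e_i,y)$. If one of these theta functions vanishes on $Z$, then no $z_v$ meets $\Omega_a$. So we may assume that $f_i\in K(Z)^*$.

(1) We argue as in~\cite{BG}. For each set of $d+1$ of the $f_i$, fix a polynomial relation $\sum c_uf^u=0$ on $Z$, with $c_u\in K^*$. At a point above $\Omega_a$, two of its terms have the same absolute value, so that $Q_v(u-u',y)=v(c_u/c_{u'})$. The span of the vectors $u-u'$ obtained at this point meets every coordinate subspace of dimension $d+1$ nontrivially. It therefore has dimension at least $k$.

(2) The functions $\langle u_1\wedge\dots\wedge u_d,\xi\rangle^2$ span the quadratic forms on the cone of decomposable multivectors $\xi$, since those forms make up an irreducible representation of $GL_g$. So it suffices to prove that \eqref{eqMultiplicity} is continuous in $v$, where $\Omega=\Omega_a$ and $h_j=f^{u_j}$. By dominated convergence we may fix $r$.

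For $f\in K(Z)^*$, the numbers $w(f)$, each counted $n_w$ times, are read off from the Newton polygon of the characteristic polynomial of $f$ over $K(h_1,\dots,h_d)$. They therefore vary continuously with $v$. Applying this to monomials, we get the same for the vectors of values of any finite set of functions. Now take an arbitrarily large level $\ell$. For $v'$ close enough to $v$, we can match the extensions $w$ and $w'$, with multiplicities, so that each finite difference $\nu_a-\nu_{a'}$ changes by at most $1$. By \eqref{eqTheta}, $\min_a\nu_a=O(1/\ell)$. If $a$ attains the minimum at $w$, then $\nu_a\leq1+O(1/\ell)$ at both $w$ and $w'$. By \eqref{eqTheta} again, $y(w)$ and $y(w')$ are both within $O(\ell^{-1/2})$ of $a/\ell$ in $T$. The implied constants are locally uniform in $v$, which proves the continuity.
\end{proof}

\subsection*{Passing to the boundary}
The hyperplanes \eqref{eqWalls}, together with the walls of the unit cube, form an arrangement. Partition $\Sigma$ into finitely many connected semialgebraic sets on which its combinatorial type is constant. By Lemma~\ref{lemFamily}(1), the cycle $z_v$ is a combination of the $d$-cells of the arrangement in $[0,1)^g$. By Lemma~\ref{lemFamily}(2), the coefficients, which lie in $\wdg^dV$, are constant on each piece of the partition. After barycentric subdivision, $z_v$ is a sum of boundedly many affine simplices in $[0,1]^g$, with coefficients in a fixed finite set and with vertices semialgebraic in $v$.

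Such sums, with degenerate simplices allowed, are parametrized by a compact semialgebraic set. Defining the same current on $T$ is a closed semialgebraic equivalence relation on it. By~\cite{Br}, the quotient $\mathcal Z$ is again a compact semialgebraic set, and by compactness its topology is that of currents. Let $Y$ be the closure of the graph of the bounded continuous semialgebraic map
\[
v\longmapsto\bigl((v(c))_c,\,z_v\bigr),\qquad v\in\Sigma,
\]
where $c$ runs through our list and $z_v\in\mathcal Z$. Then $Y$ is compact and semialgebraic, and $\beta$ extends to a map $Y\to\Delta$ with $\beta^{-1}(\Delta^\circ)=\Sigma$. The forms $Q_p$, the equations \eqref{eqWalls} and the polyhedral cycles $z_p$ now make sense for all $p\in Y$, and are continuous in $p$. Formula \eqref{eqTrace} persists.

For a face $\tau$ of $\Delta$, put $Y_\tau=\beta^{-1}(\tau)$. Triangulate $Y$ so that these are subcomplexes. Order $P$ totally, extending inclusion, and write $\tau_i$ for the $i$th facet of $\tau$.

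\begin{lemma}
\label{lemChains}
There are chains $b_\tau\in C_{\dim\tau}(Y_\tau,\Z/N)$ with $\partial b_\tau=\sum_i(-1)^ib_{\tau_i}$ for $\dim\tau>0$, such that $b_\tau$ has degree $1$ when $\tau$ is a vertex.
\end{lemma}
\begin{proof}
Dualizing Lemma~\ref{lemInjective}, we find a relative cycle $b_\Delta$ of $(Y,\beta^{-1}(\partial\Delta))$ that maps to the fundamental class of $(\Delta,\partial\Delta)$. Consider the complex $\bigoplus_\tau C_a(Y_\tau,\Z/N)$, graded by $\dim\tau$, with differential $(\delta b)_\tau=\sum(-1)^ib_{\tau_i}$. A simplex of $Y$ lies in $Y_\tau$ precisely when $\tau$ contains a certain nonempty face. So this complex is exact except in top degree, where its cohomology is the group of relative chains. We can therefore solve $\partial b=\delta b$ by descending induction on $\dim\tau$. By the same induction, $\beta_*b_\tau$ is the fundamental class of $(\tau,\partial\tau)$.
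\end{proof}

\subsection*{Constructing the cocycle}
Let $Y'$ be a compact polyhedron and $T'$ an oriented torus of dimension $e$. Call a closed subset $H\subset Y'\times T'$ \emph{thin} if each fibre $H_p$ is a polyhedron of dimension at most $e-k$. A class in $H^k_H(Y'\times T',\Z)$ restricts on each fibre to the Poincar\'e dual of an integral $(e-k)$-cycle on $H_p$.

\begin{lemma}
\label{lemThin}
If $H$ is thin, such a class is determined by these cycles. Every family of integral $(e-k)$-cycles on the $H_p$ that is continuous as a family of currents arises from a class.
\end{lemma}
\begin{proof}
Let $\rho:H\to Y'$ be the projection. By Verdier duality, and because $R^i\rho_*\Z=0$ for $i>e-k$,
\[
H^k_H(Y'\times T',\Z)=\Hom(R\rho_*\Z,\Z[k-e])=\Hom(R^{e-k}\rho_*\Z,\Z).
\]
A map of sheaves is determined by its stalks, which gives the first assertion. A germ of a section of $R^{e-k}\rho_*\Z$ at $p$ comes from an integral class on a neighbourhood of $H_p$ in $T'$. Its pairing with a continuous family of cycles is a continuous integer-valued function, hence locally constant. This gives the second assertion.
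\end{proof}

For $\eta\in\wdg^kV$, let $z_p(\eta)$ be the integral cycle obtained by applying $\xi\mapsto\xi\wedge\eta\in\wdg^gV=\Z$ to the coefficients of $z_p$. We regard a flag in $P$ as a face of $\Delta$.

\begin{proposition}
\label{propCocycles}
For the flags $\tau=(W_0\subsetneq\dots\subsetneq W_j)$ in $P$, there are singular $k$-cocycles $c_\tau$ on $Y_\tau\times T_{W_j}$, with values in $\Hom(\wdg^kW_0,\Z)$, such that:
\begin{enumerate}
\item for $p\in Y_\tau$ and $\eta\in\wdg^kW_0$, the pullback of $c_\tau(\eta)$ to $\{p\}\times T$ is Poincar\'e dual to $z_p(\eta)$;
\item for $\tau'\subset\tau$, the restriction of $c_\tau$ to $Y_{\tau'}\times T_{W_j}$ is obtained from $c_{\tau'}$ by pullback and restriction of coefficients.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tilde H\subset Y\times[0,1]^g$ be the compact set on which $k$ of the equations \eqref{eqWalls} hold, with vectors $u$ that are linearly independent as functionals on $W_0$. For $v\in\Sigma$ and $\eta\in\wdg^kW_0$, a cell $C$ contributes to $z_v(\eta)$ only if its tangent space in $V_\R$ is transverse to $W_0$. So $z_v(\eta)$ is supported on the image of $\tilde H_v$. By continuity the same holds for all $p\in Y$.

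Now let $p\in Y_\tau$. Then $W_j^\perp\subset\ker Q_p\subset W_0^\perp$, so the $k$ linear forms $Q_p(u,\cdot)$ are independent and vanish on $W_j^\perp$. Hence the image $H'_\tau\subset Y_\tau\times T_{W_j}$ of the part of $\tilde H$ over $Y_\tau$ is thin. The preimage in $T$ of its fibre at $p$ is the product of that fibre with a connected torus, and has dimension at most $d$. The $d$-cycle $z_p(\eta)$ is supported there, so it is the pullback of a unique integral cycle on $T_{W_j}$. These cycles are continuous in $p$ and linear in $\eta$.

Let $H_\tau$ be the union of the preimages of the $H'_{\tau'}$ for all $\tau'\subset\tau$. It is still thin. Lemma~\ref{lemThin} gives a class $u_\tau$ with support in $H_\tau$ and coefficients in $\Hom(\wdg^kW_0,\Z)$.

By induction on $j$, we choose a representative $c_\tau$ of $u_\tau$ that vanishes on the simplices missing $H_\tau$. The cocycles coming from the proper faces of $\tau$ agree on overlaps. They therefore define a relative cocycle on the sum of the chain complexes of the $Y_{\tau'}\times T_{W_j}$. Since the $Y_{\tau'}$ are subcomplexes, this sum computes the relative cohomology of their union. By Lemma~\ref{lemThin}, the class of this cocycle is the restriction of $u_\tau$. So it differs from the restriction of any given representative of $u_\tau$ by the coboundary of a relative cochain. Extend that cochain by zero, and correct the representative by its coboundary.
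\end{proof}

\begin{theorem}
\label{thmDegree}
Let $k\geq1$ and $g\geq2k+3$. On a generic principally polarized abelian variety of dimension $g$ over an algebraically closed field, every subvariety of codimension $k$ has degree divisible by $g!$.
\end{theorem}
\begin{proof}
Relative Hilbert schemes are proper, so such a subvariety specializes to an effective cycle of the same dimension and degree on our $A$, over the algebraic closure of $F$. It is therefore enough to treat the subvariety $Z$ above.

For a flag $\tau$ of dimension $j$, a chain $\sigma\in B_{k-j}(W_j^*)$ and $\eta\in\wdg^kW_0$, put
\[
\varphi(\tau,\sigma\otimes\eta)=c_\tau(b_\tau\times\sigma)(\eta)\in\Z/N.
\]
By Lemma~\ref{lemChains}, $\partial(b_\tau\times\sigma)=\sum(-1)^ib_{\tau_i}\times\sigma+(-1)^jb_\tau\times\partial\sigma$ for any chain $\sigma$. Together with Proposition~\ref{propCocycles}(2), this shows that $\varphi$ is a $k$-cocycle on $\cQ_P$. The chain $b_{(V)}$ has degree $1$. So Proposition~\ref{propCocycles}(1), \eqref{eqTrace} and \eqref{eqGamma} give
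\[
\pm\frac{\deg Z}{d!}\equiv\sum_J\varphi(e_J\otimes e_J^*)=\binom gk\,k!\,\varphi(\gamma)=N\varphi(\gamma)\equiv0\pmod N.\qedhere
\]
\end{proof}

\section{Rational points on divisors of small level}
\label{section3}

In this section we prove our main result, Theorem~\ref{thmCW}. We shall choose a log canonical centre of the given divisors. If its codimension is small, it meets its Galois conjugates and is forced to equal them. If its codimension is larger, a vanishing theorem makes its degree too small for Theorem~\ref{thmDegree}.

\subsection*{A degree bound from vanishing}
In the next lemma, we give meaning to rational multiples of $\Theta$ by means of the isogenies $[b]$, as in~\cite{JP}.

\begin{lemma}
\label{lemMuntz}
Let $(A,\Theta)$ be defined over an algebraically closed field of characteristic zero. Let $X\subset A$ be a closed subscheme of codimension $k$, with ideal $\mathcal J$, and let $c>0$. Suppose that $[b]^*\mathcal J\otimes\OO(m\Theta)$ has no higher cohomology whenever $b,m$ are positive integers with $m>cb^2$. Then
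\[
\deg X\leq c^k\sqrt{2k+1}\,\frac{(g+k+1)!}{(2k+1)!}.
\]
\end{lemma}
\begin{proof}
Let $h$ be the Hilbert polynomial of $X$ with respect to $\Theta$, and put $d=g-k$. By Riemann--Roch, $\chi([b]^*\OO_X\otimes\OO(m\Theta))=b^{2g}h(m/b^2)$. For $m>cb^2$, the hypothesis shows that this lies between $0$ and $h^0(\OO(m\Theta))=m^g$. Hence $0\leq h(x)\leq x^g$ for all real $x\geq c$. So the polynomial
\[
(t/c)^g\,h(c/t)=\frac{\deg X}{d!\,c^k}\,t^k+a_{k+1}t^{k+1}+\dots+a_gt^g
\]
has norm at most $1$ in $L^2[0,1]$. By the classical formula of M\"untz, the distance in that space from $t^k$ to the span of $t^{k+1},\dots,t^g$ is
\[
\frac1{\sqrt{2k+1}}\prod_{j=k+1}^g\frac{j-k}{j+k+1}=\frac{d!\,(2k+1)!}{\sqrt{2k+1}\,(g+k+1)!}.\qedhere
\]
\end{proof}

\subsection*{The generic abelian variety}
We refer to \cite[Chapter~9]{La} for multiplier ideals and log canonical thresholds. We use two further facts about smooth varieties in characteristic zero. First, the log canonical threshold at a point of a sum of ideals is at most the sum of their thresholds \cite[Theorem~2.9]{DK}. Second, for a log canonical pair, every component of the intersection of two log canonical centres is again a log canonical centre \cite[Proposition~1.5]{Ka}. The latter is stated for divisors, and applies to an ideal on replacing it locally by an average of general members.

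\begin{proposition}
\label{propGeneric}
Let $(A,\Theta)$ be generic, of dimension $g$, over a field $K$. Let $D_1,\dots,D_r$ be effective divisors defined over $K$, of positive levels $n_1,\dots,n_r$, with $\sum n_i\leq g/40$. Then $\bigcap D_i$ contains a geometrically irreducible $K$-subvariety of dimension greater than $3g/4$.
\end{proposition}
\begin{proof}
We have $g\geq40$. Work over $\overline K$, and put $\kappa=\lfloor(g-3)/2\rfloor$ and $M=\prod n_i$. Consider the ideal
\[
\fa=\sum_i\OO\bigl(-(M/n_i)D_i\bigr),
\]
which is defined over $K$. The $D_i$ are ample, so its zero set $\bigcap D_i$ is nonempty, of codimension at most $r\leq\kappa$. At each of its points, the threshold of $\fa$ is at most $\sum n_i/M$.

Let $c$ be the largest number such that $(A,\fa^{c/M})$ is log canonical outside a closed set of codimension greater than $\kappa$. Then $c$ is rational, $0<c\leq g/40$, and the pair has a log canonical centre of codimension at most $\kappa$. Among these centres, choose one, $Z$, whose codimension $k$ is largest. It lies in $\bigcap D_i$.

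Suppose first that $2k\leq\kappa$, and let $Z'$ be a Galois conjugate of $Z$. It is also a log canonical centre. Since $A$ is simple, any two subvarieties whose dimensions add up to at least $g$ meet \cite[Chapter~8]{De}. A component of $Z\cap Z'$ has codimension at most $2k\leq\kappa$. So the pair is log canonical at its generic point, and it is a log canonical centre. By the choice of $k$, we get $Z=Z'$. Thus $Z$ is defined over $K$, and $k<g/4$, as required.

It remains to rule out the case $2k>\kappa$. Consider the multiplier ideal
\[
\mathcal J=\mathcal J\bigl(\fa^{(c-\delta)/M}\cdot\mathcal I_Z^{\epsilon}\bigr),\qquad0<\delta\ll\epsilon\ll1,
\]
with $\delta,\epsilon$ rational. On a log resolution $\mu$ of $\fa\,\mathcal I_Z$, look at the divisors whose images have codimension at most $\kappa$. Those with positive log discrepancy for $\fa^{c/M}$ still have positive log discrepancy after the perturbation. For those with log discrepancy zero, it becomes negative if the image lies in $Z$, and positive otherwise. So the subscheme $X$ defined by $\mathcal J$ is supported on the union of $Z$ and a set of codimension greater than $\kappa$. By Theorem~\ref{thmDegree}, $\deg X\geq\deg Z\geq g!$.

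Let $F_1$ and $F_2$ be the divisors on the resolution defined by $\fa$ and $\mathcal I_Z$. Then $M\mu^*\Theta-F_1$ is nef, since its line bundle is a quotient of a direct sum of numerically trivial ones. Also $e\mu^*\Theta-F_2$ is nef for some $e$ depending only on $Z$. The Kawamata--Viehweg--Nadel vanishing theorem, applied after the \'etale base change $[b]$, shows that $\mathcal J$ satisfies the hypothesis of Lemma~\ref{lemMuntz} with $c+\epsilon e$ in place of $c$. Letting $\epsilon$ tend to zero, and writing $m=2k+1$, we obtain
\[
c^k\geq\frac{m!}{\sqrt m}\cdot\frac{g!}{(g+k+1)!}.
\]
From $2k>\kappa$ we get $g\leq2m$, and hence $k\geq10$. By the inequality of the means,
\[
(g+k+1)!/g!\leq(g+1+k/2)^{k+1}\leq(2.3\,m)^{k+1}.
\]
Using Stirling's bound $m!\geq\sqrt{2\pi m}\,(m/\mathrm e)^m$, we find
\[
c^k\geq\frac{\sqrt{2\pi}}{2.3\,\mathrm e}\Bigl(\frac m{2.3\,\mathrm e^2}\Bigr)^k>0.4\,\Bigl(\frac g{34}\Bigr)^k>\Bigl(\frac g{40}\Bigr)^k.
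\]
This contradicts $c\leq g/40$.
\end{proof}

\subsection*{Spreading out}
Theorem~\ref{thmDegree} imposes infinitely many conditions on $A$, and we do not specialize it to finite fields. Proposition~\ref{propGeneric}, however, concerns a bounded family of divisors, and so it spreads out.

\begin{theorem}
\label{thmCW}
For every $g$ there is a nonempty open subscheme $\cU_g\subset\cA_g$ with the following property. Let $(A,\Theta)$ be a principally polarized abelian variety over a field $K$, with moduli point in $\cU_g$. Let $D_1,\dots,D_r$ be effective divisors defined over $K$, of positive levels $n_1,\dots,n_r$, with
\[
n_1+\dots+n_r\leq g/40.
\]
Then $D_1\cap\dots\cap D_r$ contains a geometrically irreducible $K$-subvariety of dimension greater than $3g/4$. If $K$ is finite, it has a $K$-rational point.
\end{theorem}
\begin{proof}
There are finitely many choices of the $n_i$, so we may fix one. Pulling back the Poincar\'e bundle along the graph of the polarization gives a symmetric line bundle of level~$2$, defined over $K$, whose cube is very ample. Using Hilbert schemes, we therefore get a scheme $\mathcal H$ of finite type over $\Z$, carrying a family of tuples $(A,\Theta,D_1,\dots,D_r)$, such that each tuple over any field $K$ comes from a point of $\mathcal H(K)$.

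Let $h\in\mathcal H$ lie over the generic point of $\cA_g$. Apply Proposition~\ref{propGeneric} over the residue field of $h$. The resulting subvariety extends to a family of geometrically irreducible subvarieties of $\bigcap D_i$, of constant dimension, over a dense open subset of the closure of $h$. By noetherian induction, finitely many of these locally closed sets cover the generic fibre of $\mathcal H\to\cA_g$. The complement of their union is constructible, and its image misses the generic point. So that image misses a nonempty open set $\cU_g$.

The subvarieties that we have found lie in finitely many families. By the Lang--Weil estimate~\cite{LW}, they have points over every finite field of definition with more than $q_0(g)$ elements. We finish by removing from $\cU_g$ the fibres over the primes up to $q_0(g)$.
\end{proof}

\section{Conditions for a universal group law}
\label{section4}

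We now apply Theorem~\ref{thmCW} to group laws, and show that its order of growth cannot be improved. The conclusions are collected in Theorem~\ref{thmLaws} and Corollary~\ref{corLaws}. The following definition covers both the projective models of~\cite{AKR} and the Edwards models of~\cite{BL,FKM}.

\begin{definition}
Let $(\iota_1,\dots,\iota_s):A\to\PP^{N_1}\times\dots\times\PP^{N_s}$ be an embedding over $K$, given by line bundles $L_1,\dots,L_s$ of positive levels $\ell_1,\dots,\ell_s$. An \emph{addition law} for the first factor is a tuple $(p_0,\dots,p_{N_1})$ of multihomogeneous forms over $K$, of a common multidegree in the coordinates of $x$ and of $x'$. We require that the $p_i$ do not all vanish on $A\times A$, and that they give $\iota_1(x+x')$ wherever one of them is nonzero. The \emph{weight} of the law is $\sum d_j\ell_j$, where $d_j$ is the degree in the coordinates $\iota_j(x)$. The law is \emph{universal} if the $p_i$ have no common zero in $A(K)\times A(K)$.
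\end{definition}

A biquadratic law on a projective embedding of level $\ell$ has weight $2\ell$. An Edwards model is given by two bundles of level~$2$. Its laws have multidegree $(1,1,1,1)$, and so weight~$4$.

\subsection*{Divisors without rational points}
The next lemma is a small variation on the norm construction in \cite[Theorem~3.1]{AKR}.

\begin{lemma}
\label{lemNorm}
Let $L$ be a base point free line bundle on an abelian variety $A$ of dimension $g$ over $\F_q$, and let $r\geq3g$. Then $L^r$ has a section that vanishes at no point of $A(\F_q)$.
\end{lemma}
\begin{proof}
The sections of $L$ over $\F_{q^r}$ that vanish at a given rational point form a hyperplane. There are at most $(1+\sqrt q)^{2g}<q^r$ such hyperplanes, so some section lies in none of them. Take its norm to $\F_q$.
\end{proof}

Taking $L$ of level~$2$, we see that Theorem~\ref{thmCW} would be false, for every $A$ over a finite field, with $6g$ in place of $g/40$.

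\subsection*{The least level and the least degree}

\begin{theorem}
\label{thmLaws}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g$ over a finite field $K$.
\begin{enumerate}
\item If its moduli point lies in $\cU_g$, then every universal addition law, on any model as above, has weight greater than $\ell_1+g/40$.
\item In all cases, $A$ has an embedding of level $6g$ with a universal biquadratic law. Moreover, the embedding by the complete linear series of any symmetric line bundle of level at least $3$ has a universal law of bidegree $(6g+2,6g+2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the description of addition laws due to Lange and Ruppert~\cite{LR}. Let $m_\pm(x,x')=x\pm x'$, and let the $X_i$ be the coordinates on the first factor.

(1) The $p_i$ are sections of a bundle $M\boxtimes M'$, where the level of $M$ is the weight $w$. The $m_+^*X_i$ generate $m_+^*L_1$, so $p_i=\sigma\cdot m_+^*X_i$ for a section $\sigma$ of $(M\boxtimes M')\otimes m_+^*L_1^{-1}$. This section vanishes at no rational point. For general $x'$, the bundle $M\otimes T_{x'}^*L_1^{-1}$, where $T_{x'}$ denotes translation, has a nonzero section. It is nontrivial because $L_1$ is ample, so its level $w-\ell_1$ is positive. The restriction of $\sigma$ to $A\times\{0\}$ now defines an effective divisor of level $w-\ell_1$ without rational points, and Theorem~\ref{thmCW} applies.

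(2) A line bundle $L$ of level at least $3$ gives a projectively normal embedding~\cite{Se}. If $L$ is symmetric, then $m_+^*L\otimes m_-^*L\cong L^2\boxtimes L^2$. First let $L$ be the $3g$th power of the symmetric bundle of level~$2$, and let $\sigma\in H^0(L)$ be given by Lemma~\ref{lemNorm}. The sections $\sigma(x-x')X_i(x+x')$ are then biquadratic forms, and they make up a universal law. For a given symmetric $L$, use the lemma to choose sections $\sigma$ of $L^{3g+1}$ and $\sigma'$ of $L^{3g}$, and take $\sigma(x-x')\,\sigma'(x+x')\,X_i(x+x')$.
\end{proof}

\begin{corollary}
\label{corLaws}
Let $(A,\Theta)$ be defined over a finite field, with moduli point in $\cU_g$.
\begin{enumerate}
\item The least level $\ell$ of a projective embedding with a universal biquadratic law satisfies $g/40<\ell\leq6g$.
\item On the embedding given by $|4\Theta|$, the least $m$ for which there is a universal law of bidegree $(m,m)$ satisfies $1+g/160<m\leq6g+2$.
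\item If $g\geq80$, then no Edwards model of $A$ has a universal law of multidegree $(1,1,1,1)$.
\end{enumerate}
\end{corollary}

\subsection*{Scope of the hypotheses}
Some condition on the moduli point is necessary. A product of $g$ Edwards curves with nonsquare parameters has a divisor of level~$2$ without rational points, for every $g$. Our proof does not describe the complement of $\cU_g$. It therefore leaves out finitely many characteristics for each $g$, and says nothing about special loci such as the Jacobians. We also do not know the best constant in Theorem~\ref{thmCW}.

\begin{thebibliography}{EGFS}

\bibitem[AKR]{AKR} C. Arene, D. Kohel and C. Ritzenthaler, \emph{Complete addition laws on abelian varieties}, LMS J. Comput. Math. \textbf{15} (2012), 308--316.

\bibitem[BL]{BL} D. J. Bernstein and T. Lange, \emph{Faster addition and doubling on elliptic curves}, ASIACRYPT 2007, Lecture Notes in Comput. Sci. 4833, 29--50.

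\bibitem[Bh]{Bh} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BG]{BG} R. Bieri and J. R. J. Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984), 168--195.

\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017), 87--139.

\bibitem[Br]{Br} G. W. Brumfiel, \emph{Quotient spaces for semialgebraic equivalence relations}, Math. Z. \textbf{195} (1987), 69--78.

\bibitem[CLD]{CLD} A. Chambert-Loir and A. Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277.

\bibitem[De]{De} O. Debarre, \emph{Complex tori and abelian varieties}, SMF/AMS Texts and Monographs 11, 2005.

\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{34} (2001), 525--556.

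\bibitem[Ed]{Ed} H. M. Edwards, \emph{A normal form for elliptic curves}, Bull. Amer. Math. Soc. \textbf{44} (2007), 393--422.

\bibitem[EGFS]{EGFS} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ES]{ES} P. Engel and S. Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem[FKM]{FKM} E. V. Flynn and K. Khuri-Makdisi, \emph{An analog of the Edwards model for Jacobians of genus 2 curves}, arXiv:2211.01450.

\bibitem[Gu1]{Gu1} W. Gubler, \emph{Tropical varieties for non-archimedean analytic spaces}, Invent. Math. \textbf{169} (2007), 321--376.

\bibitem[Gu2]{Gu2} W. Gubler, \emph{Forms and currents on the analytification of an algebraic variety (after Chambert-Loir and Ducros)}, Nonarchimedean and tropical geometry, Springer, 2016, 1--30.

\bibitem[JP]{JP} Z. Jiang and G. Pareschi, \emph{Cohomological rank functions on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 815--846.

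\bibitem[vdK]{vdK} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980), 269--295.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ka]{Ka} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. \textbf{308} (1997), 491--505.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{A conjecture of Ax and degenerations of Fano varieties}, Israel J. Math. \textbf{162} (2007), 235--251.

\bibitem[LW]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[LR]{LR} H. Lange and W. Ruppert, \emph{Complete systems of addition laws on abelian varieties}, Invent. Math. \textbf{79} (1985), 603--610.

\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Lu]{Lu} G. Lusztig, \emph{The discrete series of $GL_n$ over a finite field}, Ann. of Math. Studies 81, 1974.

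\bibitem[Mu]{Mu} D. Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem[Se]{Se} T. Sekiguchi, \emph{On projective normality of abelian varieties II}, J. Math. Soc. Japan \textbf{29} (1977), 709--727.

\end{thebibliography}

\end{document}
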